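\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathscr C}}
\def\cD{{\mathscr D}}
\def\cG{{\mathscr G}}
\def\cH{{\mathscr H}}
\def\cO{{\mathscr O}}
\def\cR{{\mathscr R}}
\def\cS{{\mathscr S}}
\def\cV{{\mathscr V}}
\def\one{{\mathbf 1}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{thm}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nolabel}[thm]{}

\begin{document}
\title{Supersymmetry and the existence of K3 $\sigma$--models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a convergent form of conformal perturbation theory, and use it to
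construct an $80$--parameter analytic family of $N=(4,4)$ superconformal field
theories of central charge $6$ on the plane. The family passes through the K3
$\sigma$--model of Gaberdiel, Taormina, Volpato and Wendland, and integrates all
of its $N=(4,4)$ moduli. We prove locality, operator product expansions, the
superconformal Ward identities and reflection positivity at nonzero values of
the couplings. The generic member is not a $\Z_2$--orbifold of a torus model.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{BHS}, Ben-Zvi, Heluani and Szczesny showed that a hyperk\"ahler metric
gives an $N=4$ superconformal structure on the chiral de Rham complex of
\cite{MSV}. Heluani \cite{Hel} later split this structure into two commuting
copies. These results are modeled on a prediction about a different object. The
$\sigma$--model with compact hyperk\"ahler target should be a unitary conformal
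field theory, with one holomorphic and one antiholomorphic copy of the $N=4$
algebra (see \cite{AGF}). The fields of the chiral de Rham complex are all
holomorphic, and its cohomology describes only a half-twisted limit of this
theory \cite{Kap,Wit}.

The first case which is not flat is that of a K3 surface. Here one expects an
$80$--dimensional moduli space of theories \cite{Sei,AM,NW}, and the existence of
such moduli spaces underlies the conformal field theory picture of mirror
symmetry \cite{KS}. The known constructions start from free fields \cite{KO} or
rational models, and proceed by orbifolds and current--current deformations
\cite{Mor}. They reach only special loci; the $\Z_2$--orbifolds of tori, for
example, depend on $16$ parameters. The other directions are described by
conformal perturbation theory, a power series whose terms are divergent
integrals. Dixon \cite{Dix} gave a physical argument that supersymmetry removes
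the obstructions at each order, while Kriz \cite{Kriz} has questioned whether
such deformations exist even formally.

In this paper we prove that they exist, and that the series converge. Our
starting point is the K3 model of \cite{GTVW}, which is a lattice theory. For
every $g$ in a neighborhood of zero in its $80$--dimensional space of moduli, we
construct correlation functions of arbitrarily many fields on the plane. They are
analytic in $g$, local and conformally covariant, they satisfy the Ward
identities of the $N=(4,4)$ algebra, and they are reflection positive. For
generic $g$, fifteen of the eighteen holomorphic fields of weight one cease to be
holomorphic, and only the three belonging to the $N=4$ algebra remain. The precise
statement is Theorem \ref{thm:main}. As far as we know, this is the first
construction of K3 theories over a parameter set of full dimension. It concerns
the Neveu--Schwarz sector in genus zero, and does not reach large volume.

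Our approach separates convergence from supersymmetry. An interaction is encoded
by an element $K$ of a Banach space of ``polymer activities''. Every small $K$
has a dilation operator, whose leading spectral subspaces we take as fields, and
products of these fields are analytic in $K$. Deforming by a marginal field then
becomes an analytic differential equation for $K$, which has a solution for
general reasons. What remains is a list of identities between analytic functions.
These can be checked on Taylor coefficients, and this is where the $N=4$ algebra
is used. Reflection positivity is not an identity, and has a separate proof.

Several of the tools have a history. Polymer activities, with their division into
small and large sets, come from Brydges and Yau \cite{BY}, and we sum over them
as in \cite{KP}. Lemma \ref{lem:bound} is a form of Onsager's electrostatic
inequality \cite{Ons}. Convergent constructions of scale invariant theories near
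free fermions are given in \cite{BFM,GMR}. The formula for the derivative of a
correlation function, and the associated connection, appear formally in
\cite{RSZ} (see also \cite{HH}). The observation that an $N=4$ modulus is
invariant up to total derivatives is the standard ingredient in arguments of
Dixon's type.

The paper is arranged as follows. Section \ref{sec:lattice} reviews the $N=4$
algebra and the lattice model, and proves the one estimate on it that we need.
Section \ref{sec:polymers} introduces polymers, and Section \ref{sec:fields}
constructs fields and their products. The differential equation is set up in
Section \ref{sec:flow}, and shown to preserve supersymmetry in Section
\ref{sec:susy}. The main theorem is stated and proved in Section \ref{sec:main}.

\section{Recollections on $N=4$ and a lattice model}\label{sec:lattice}

\subsection{The $N=4$ algebra}

\begin{nolabel}
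The $N=4$ vertex algebra is generated by a Virasoro field $T$ with modes $L_n$,
an $\mathfrak{sl}_2$ triple $J^0,J^\pm$ of weight $1$, and two doublets of odd
fields of weight $3/2$ \cite[Section 2]{BHS}. For $W$ of weight $h$ we write
$W(z)=\sum W_{(k)}z^{-k-1}$ and $W_n=W_{(n+h-1)}$. Let $\cG^\pm$ be the planes of
odd generators on which $J^0_0=\pm1$. They are dual to each other, and
\begin{equation}\label{eq:GG}
[G_r,G'_t]=(G,G')\bigl(L_{r+t}+\tfrac12(r-t)J^0_{r+t}\bigr),
\qquad G\in\cG^+,\ G'\in\cG^-,\ r,t=\pm\tfrac12 .
\end{equation}
The $N=(4,4)$ algebra has a second, antiholomorphic copy, denoted by bars. By a
\emph{current} we mean a generator of either copy.
\end{nolabel}

\begin{lem}\label{lem:modulus}
Let $\Phi$ be a vector with $J^0_0\Phi=\Phi$, which is killed by all positive
modes, by $J^+_0$ and $(J_0^-)^2$, and by $\cG^+_{-1/2}$. Let
$\chi=G'_{-1/2}\Phi$ with $G'\in\cG^-$. Then $L_0\chi=\chi$, and every
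holomorphic current $W$ satisfies
\[
W_{(0)}\chi=L_{-1}W_{(1)}\chi,\qquad W_{(k)}\chi=0\quad(k\geq2).
\]
The same holds with the signs of all charges reversed.
\end{lem}

\begin{proof}
By (\ref{eq:GG}), $L_0\Phi=\frac12\Phi$. Modes $W_n$ with $n\geq1$ kill $\chi$,
since their brackets with $G'_{-1/2}$ are positive modes. The vector $\Phi$
generates a doublet. On applying the modes $G_{-1/2}$ to this doublet we get no
triplets, because $\cG^+_{-1/2}\Phi=0$. So $\chi$ is $\mathfrak{sl}_2$--invariant,
which settles the even currents. For $G\in\cG^+$, (\ref{eq:GG}) gives
$G_{-1/2}\chi=(G,G')L_{-1}\Phi$ and $G_{1/2}\chi=(G,G')\Phi$. The case
$G\in\cG^-$ follows by $\mathfrak{sl}_2$--invariance.
\end{proof}

\subsection{The model}

\begin{ex}\label{ex:model}
Consider the integral lattice
\[
\Gamma=\Bigl\{\tfrac1{\sqrt2}(a,b)\in\R^{6,6}:\ a,b\in\Z^6,\
\textstyle\sum a_i\in2\Z,\ a-b\in(2\Z)^6\cup(2\Z+1)^6\Bigr\}.
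\]
Let $\cH$ be the state space of the theory of six holomorphic and six
antiholomorphic bosons with momenta in $\Gamma$, and $\la\ \ra_0$ its correlation
functions. The fields of weight $(1,0)$ generate six copies of
$\widehat{\mathfrak{sl}}_2$ at level one. By \cite{GTVW} (see also \cite{HM}),
$\cH$ is the Neveu--Schwarz sector of a K3 model, the $\Z_2$--orbifold of the
$D_4$ torus model, and it has a unitary $N=(4,4)$ structure of central charge $6$
whose $\mathfrak{sl}_2$ is the first copy on each side. The \emph{charges}
$(J^0_0,\bar J^0_0)$ are thus $(a_1,b_1)$.

Let $e_\alpha$ be the orthonormal basis of oscillator monomials, $\Delta_\alpha$
the \emph{dimension} $L_0+\bar L_0$ of $e_\alpha$, and $\cH_\Delta$ the subspace
of dimension $\Delta$. The series $\sum x^{\Delta_\alpha}$ converges for
$0<x<1$. The following facts are read off from $\Gamma$.
\begin{enumerate}
\item $\cH_0=\C\one$. Even vectors have integral dimension, and odd vectors have
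dimension in $\{\frac32,\frac52,\dots\}$.
\item The subspaces $\cC^\pm\subset\cH_1$ of charges $\pm(1,1)$ have rank $20$.
\item No vector in $\cH_1$ has a charge $\pm3$. No vector in $\cH_{3/2}$ has
charges $\pm(2,1)$ or $\pm(1,2)$.
\end{enumerate}
Unitarity takes the following form. There is an antilinear involution $\theta$,
which reverses charges, preserves the $N=(4,4)$ algebra, and permutes the
$e_\alpha$ up to phases. Put
\begin{equation}\label{eq:Theta}
\Theta\bigl(a_1(z_1)\cdots a_n(z_n)\bigr)
=(\theta a_n)(\bar z_n)\cdots(\theta a_1)(\bar z_1).
\end{equation}
Then $\la\Theta F\ra_0=\overline{\la F\ra_0}$, and $\la\Theta F\cdot F\ra_0\geq0$
if $F$ is a linear combination of products supported in the upper half plane.
\end{ex}

\begin{nolabel}
The space of \emph{moduli} is
\[
\cV_\C=\cG^-_{-1/2}\,\bar\cG^-_{-1/2}\,\cC^+=\cG^+_{-1/2}\,\bar\cG^+_{-1/2}\,\cC^- .
\]
It has rank $2\cdot2\cdot20=80$. Let $\cV\cong\R^{80}$ be the part fixed by
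$\theta$. Averaging the two descriptions, we write each $g\in\cV_\C$ as
\begin{equation}\label{eq:g}
g=\sum_\nu (G_\nu)_{-1/2}(\bar G_\nu)_{-1/2}\Phi_\nu ,
\end{equation}
where the tensor $\sum G_\nu\otimes\bar G_\nu\otimes\Phi_\nu$ is linear in $g$
and compatible with $\theta$.
\end{nolabel}

\subsection{A bound on correlation functions}

\begin{defn}
A \emph{packing} $\omega$ is a finite set of triples $(z,r,\alpha)$ for which the
open discs $B(z,r)$ are disjoint. It stands for the product of the fields
$(r/2)^{\Delta_\alpha}e_\alpha(z)$. The number $\la\omega\ra_0$ is invariant
under translations and dilations.
\end{defn}

\begin{lem}\label{lem:bound}
For every packing, $|\la\omega\ra_0|\leq1$. If $\omega$ lies in $B(0,\rho)$ with
$\rho\leq1/8$, then
\begin{equation}\label{eq:expand}
\omega=\sum_\alpha c_\alpha(\omega)\cdot(0,1,\alpha),\qquad
|c_\alpha(\omega)|\leq(4\rho)^{\Delta_\alpha},
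\end{equation}
in every correlation function whose other discs are disjoint from $B(0,1)$.
\end{lem}

\begin{proof}
The absolute value of a correlation function is a product over the twelve bosons,
so consider a single one, with modes $\beta_n$. At $z_i$ insert the coherent state
$\exp(\sum_n x_{in}r_i^n\beta_{-n}/\sqrt n)\,e^{p_i}$, with finitely many
$x_{in}\in\C$ nonzero. The correlation function $f(x)$ vanishes unless
$\sum p_i=0$. Let $\sigma_i$ be the real measure on $\partial B(z_i,r_i)$ with
mass $p_i$ and Fourier coefficients $\int e^{\sqrt{-1}n\vartheta}d\sigma_i=\sqrt
n\,x_{in}$. Wick's theorem gives
\[
\log|f(x)|=\sum_{i<j}\iint\log|z-w|\,d\sigma_i(z)\,d\sigma_j(w).
\]
The measure $\sum\sigma_i$ has mass zero, so its logarithmic energy is
nonnegative. Hence
\[
\log|f(x)|\leq-\frac12\sum_i\iint\log|z-w|\,d\sigma_i\,d\sigma_i
=\sum_i\Bigl(-\frac{p_i^2}2\log r_i+\frac12\sum_n|x_{in}|^2\Bigr).
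\]
A normalized monomial with occupation numbers $N_{in}$ is the coefficient of
$\prod(x_{in}r_i^n)^{N_{in}}/\sqrt{N_{in}!}$. Cauchy's estimate at
$|x_{in}|^2=N_{in}$ bounds the correlation function of such monomials, of weights
$h_i$, by $\prod r_i^{-h_i}e^{h_i/2}\leq\prod(2/r_i)^{h_i}$. This is the first
claim.

Apply the same argument with one more disc, the exterior of $B(0,\rho)$. It shows
that the component along $e_\alpha$ of the state created by $\omega$ is at most
$(2\rho)^{\Delta_\alpha}$. Then (\ref{eq:expand}) is the usual convergent
expansion in intermediate states.
\end{proof}

\section{Polymers}\label{sec:polymers}

\begin{defn}
A \emph{polymer} $p=(x,X,\omega)$ consists of a nonempty finite set $X\subset\C$,
the \emph{skeleton}, whose \emph{zone} $\bigcup_{y\in X}B(y,1)$ is connected; an
\emph{anchor} $x\in\C$ with $\dist(x,X)\leq2$; and a packing $\omega$ inside the
zone. We write $|p|$ for the area of the zone. Polymers are \emph{compatible} if
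their zones are disjoint.

For a complex Borel measure $k$ on polymers put $\|k\|=\int e^{|p|}\,d|k|$. Let
$\cS$ be the Banach space of such measures on polymers anchored at $0$, and let
$\tau_x$ denote translation. An \emph{activity} is a measure
\[
K=\int_\C\tau_xk_x\,d^2x+\int_\R\tau_xk'_x\,dx,
\qquad \|K\|:=\sup\|k_x\|+\sup\|k'_x\|<\infty,
\]
with $k_x,k'_x\in\cS$ even. The second term is used only in Section
\ref{sec:main}.
\end{defn}

\noindent{\bf Convention:} Reordering, rotating or reflecting a packing multiplies
the product of fields by a phase, which we absorb into the measure. Rotations and
$\Theta$ then act isometrically on $\cS$, which is also graded by parity and
charges. The symbol $\pm$ in sums over partitions is the Koszul sign. All our
operators are given by Borel kernels, so they commute with integrals of Borel
families of measures. We identify $e_\alpha$ with $2^{\Delta_\alpha}$ times the
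point mass at $(0,\{0\},\{(0,1,\alpha)\})$, so that $\cH\subset\cS$.

\begin{nolabel}\label{no:scale}
Fix an integer $\Lambda\geq3$ and a large number $\ell$. A zone lies within
distance $3$ of a tree of length $O(|p|)$, obtained by joining the points of a
maximal $2$--separated subset of $X$. So there is a universal $c_0$ such that the
zone has diameter at most $c_0|p|$, and the zone of $X/\ell$ has area at most
$c_0(1+|p|/\ell)$.

Put $R=(\log\ell)^2$ and $\rho=(c_0R+4)/\ell$, and call $p$ \emph{small} if
$|p|\leq R$. Define the polymer
\[
p'=\begin{cases}(x/\ell,\{x/\ell\},\omega/\ell)&\text{if $p$ is small},\\
(x/\ell,X/\ell,\omega/\ell)&\text{otherwise.}\end{cases}
\]
A point within $2$ of $X$ is taken by the rescaling to within $\rho$ of the
skeleton of $p'$. We fix $\ell$ so large that $\rho\leq1/8$, that
$|p'|\leq|p|/4$ whenever $p$ is not small, and that
\begin{equation}\label{eq:ell}
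e^{-3R/4}+\sum_{\Delta_\alpha>\Lambda+1}(4\rho)^{\Delta_\alpha}\leq\ell^{-\Lambda-1}.
\end{equation}
Positive constants $c,C$ may from now on depend on $\Lambda$ and $\ell$.
\end{nolabel}

\begin{defn}
Compatible polymers $p_1,\dots,p_n$ form a \emph{cluster} if the union of the
zones of the $p_i'$ is connected. The \emph{merger} of a cluster, with
\emph{leader} $p_1$, has the anchor of $p_1'$, and the union of the skeletons and
of the packings of the $p_i'$. There is one exception: if $n=1$ and $p_1$ is
small, we also expand the packing of $p_1'$ about its anchor by
(\ref{eq:expand}). In either case the merger is a measure
$\mathsf m(p_1,\dots,p_n)$ on polymers. We set it to zero for non-clusters. For
measures $k_1,\dots,k_j$ and an activity $K$, let
\[
\cR_K(k_1,\dots,k_j)=\sum_{n\geq0}\frac1{n!}\int
\mathsf m(p_1,\dots,p_j,q_1,\dots,q_n)\prod k_i(dp_i)\prod K(dq_i).
\]
\end{defn}

\begin{lem}\label{lem:R}
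For $\|K\|$ small, this series converges absolutely, is analytic in $K$, and
\[
\int e^{2|p|}\,d|\cR_K(k_1,\dots,k_j)|\leq C^j\prod\|k_i\|.
\]
In particular the part carried by polymers of diameter at least $d$ has norm at
most $C^je^{-cd}\prod\|k_i\|$. The derivative with respect to $K$ in a direction
$K'$ is $\cR_K(k_1,\dots,k_j,K')$.
\end{lem}

\begin{proof}
The area of a merger is at most the sum of the areas of the rescaled members.
Each cluster has a spanning forest rooted at $p_1,\dots,p_j$, whose edges join
members with overlapping rescaled zones. We always have $4|q'|\leq|q|+4\pi$. If
$q$ is anchored at $x$ and the zone of $q'$ meets a zone $Y$, then
$c_0|q'|+2\geq\dist(x/\ell,Y)$. Therefore
\[
\int_{q'\text{ meets }Y}e^{3|q'|}\,|K|(dq)
\leq e^{4\pi}\int_{q'\text{ meets }Y}e^{|q|-|q'|}\,|K|(dq)\leq C\|K\|\,|Y|\leq|Y|
\]
for small $\|K\|$. By induction on the depth, the sum over all trees attached to
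$Y$, with a factor $e^{2|q'|}|K|(dq)$ at each vertex and the usual symmetry
factors, is at most $e^{|Y|}$. Finally $e^{3|p_i'|}\leq Ce^{|p_i|}$, and the
exceptional term is bounded by (\ref{eq:expand}). The last claim follows by
termwise differentiation.
\end{proof}

\begin{nolabel}\label{no:Z}
We explain what $\cR_K$ computes. For an activity $K$ of finite total mass, let
\[
Z(K;k_1,\dots,k_j)=\sum_{n\geq0}\frac1{n!}\int_{\text{compatible}}
\la\omega_{p_1}\cdots\omega_{p_j}\omega_{q_1}\cdots\omega_{q_n}\ra_0
\prod k_i(dp_i)\prod K(dq_i).
\]
This converges by Lemma \ref{lem:bound}, and does not depend on anchors. Suppose
that the polymers of $K$ also carry real \emph{labels}. Let $\cR(K)$ be the sum of
the mergers of all clusters of polymers of $K$. Here the member with the largest
label is the leader and passes on its label, and we average over ties. By Lemma
\ref{lem:R}, $\cR$ is an analytic map on small labeled activities.

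A compatible configuration splits uniquely into clusters with compatible mergers,
and every family of clusters with compatible mergers arises in this way. By Lemma
\ref{lem:bound},
\begin{equation}\label{eq:Z}
Z(K;k_1,\dots,k_j)=\sum\pm Z\bigl(\cR(K);\cR_K(k_{I_1}),\dots,\cR_K(k_{I_t})\bigr),
\end{equation}
summed over partitions of $\{1,\dots,j\}$, where $k_I=(k_i)_{i\in I}$. Parts are
always ordered by their least elements.
\end{nolabel}

\section{Fields and their products}\label{sec:fields}

In this section $K=\int_\C\tau_x\kappa\,d^2x$, where $\kappa\in\cS$ is small,
even, neutral and rotation invariant. All constructions are analytic in $\kappa$,
and all estimates are uniform in it. Put $\delta=1/20$.

\begin{nolabel}
Let $\cD=\cR_K(\,\cdot\,):\cS\to\cS$, and write $\cD_0$ when $K=0$. Then
$\cD_0=\ell^{-\Delta}$ on $\cH_\Delta$, and by (\ref{eq:ell}) it has norm at most
$\ell^{-\Lambda-1}$ on $\cS/\cH_{\leq\Lambda+1}$. So for $\Delta\leq\Lambda$ the
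part of the spectrum of $\cD$ near $\ell^{-\Delta}$ is isolated. Let $P_\Delta$ be
its spectral projection and $\cO_\Delta$ the range, so that
$P_\Delta:\cH_\Delta\to\cO_\Delta$ is an isomorphism. We call
$\cO=\cO_{\leq\Lambda}$ the space of \emph{fields}, and put $P=P_{\leq\Lambda}$.
For $j\geq0$ and $\Delta\in\frac12\Z\cap[0,\Lambda]$,
\begin{equation}\label{eq:spec}
\|\cD^{-j}P_{\leq\Delta}\|\leq C\ell^{j(\Delta+\delta)},\qquad
\|\cD^{j}(1-P_{\leq\Delta})\|\leq C\ell^{-j(\Delta+1/2-\delta)} .
\end{equation}
The projections commute with rotations and respect parity and charges. We let
$\one$ denote a basis vector of $\cO_0$, to be normalized in Section
\ref{sec:flow}.
\end{nolabel}

\begin{nolabel}
``Level $l$'' will mean that lengths are measured in units of $\ell^l$. Given
$k_1,\dots,k_n\in\cS$, points $z_i$ and a level $m$, define measures $k_I^l$ for
$l\geq m$ and nonempty $I\subset\{1,\dots,n\}$. Start from
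$k^m_{\{i\}}=\tau_{z_i/\ell^m}k_i$ and $k_I^m=0$ for $|I|>1$, and set
\begin{equation}\label{eq:rec}
k_I^{l+1}=\sum_{I=I_1\sqcup\dots\sqcup I_t}\pm\,\cR_K(k^l_{I_1},\dots,k^l_{I_t}).
\end{equation}
The measure $k^l_I$ is anchored at the first point of $I$, and we regard it as an
element of $\cS$ placed there. Write $\{k_1\cdots k_n\}^m_l=k^l_{\{1,\dots,n\}}$.
Its norm is at most $C^{l-m}\prod\|k_i\|$, where now $C$ may depend on $n$.

By \ref{no:scale}, for $l>m$ each $z_i/\ell^l$ with $i\in I$ is within $1/8$ of
every skeleton occurring in $k_I^l$. This also holds for $l=m$ if the $k_i$ are
values of $\cR_K$, as they will be. Consequently:
\begin{equation}\label{eq:excl}
\text{if $|z_i-z_j|\leq\ell^l$, the terms of (\ref{eq:rec}) separating $i$ from
$j$ vanish.}
\end{equation}
We call a quantity \emph{negligible} if it is $O(\exp(-c\ell^{-m}))$ as
$m\to-\infty$. Factors $C^{|m|}$ do not affect this property.
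\end{nolabel}

\begin{lem}\label{lem:prod}
Let $n\geq2$, let the $z_i$ have mutual distances at least $d>0$, and let $D$ be
their diameter. Constants may depend on $n$ and $d$.
\begin{enumerate}
\item For $m<0$,
\[
\|\{k_1\cdots k_n\}_0^m\|\leq Ce^{-cD}\prod_i\ \max_{m\leq l\leq0}
\ell^{(\Lambda+1)l}\|\cD^{l-m}k_i\|.
\]
\item For a product $F=a_1(z_1)\cdots a_n(z_n)$ of fields, the limit
\[
[F]_l=\lim_{m\to-\infty}\{\cD^ma_1\cdots\cD^ma_n\}^m_l
\]
exists, with negligible error, and $\|[F]_0\|\leq Ce^{-cD}\prod\|a_i\|$.
\end{enumerate}
\end{lem}

\begin{proof}
If $|I|\geq2$, the polymers in $k_I^{l+1}$ have diameter at least $d\ell^{-l-1}$.
By Lemma \ref{lem:R},
\[
\|k_I^{l+1}\|\leq C\exp(-c\ell^{-l})\sum\prod_j\|k^l_{I_j}\|.
\]
The exponential absorbs every power of $\ell^{-l}$, and the coefficient is below
$1/2$ for all but boundedly many $l\leq0$. Induction on $|I|$ gives (1), the
factor $e^{-cD}$ coming from the last step. In (2), starting at $m-1$ instead of
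$m$ changes the data at level $m$ only in the terms with $|I|\geq2$, and by a
negligible amount. So the limit exists, and (1) and (\ref{eq:spec}) bound it.
\end{proof}

\begin{nolabel}
Put $[a(z)]_l=\cD^la$. By construction,
\begin{equation}\label{eq:cov}
[a_1(z_1)\cdots a_n(z_n)]_{l+1}=[(\cD a_1)(z_1/\ell)\cdots(\cD a_n)(z_n/\ell)]_l .
\end{equation}
So if the mutual distances are at least $\ell^{m-1}$, then
\begin{equation}\label{eq:size}
\|[F]_m\|\leq C\exp(-c\ell^{-m}D)\prod\|\cD^ma_i\| .
\end{equation}
The measures $[F_I]_l$ attached to the subproducts $F_I$ satisfy (\ref{eq:rec}).
By multilinearity,
\begin{equation}\label{eq:restart}
[F]_l=\sum\pm\,\bigl\{[F_{I_1}]_m\cdots[F_{I_t}]_m\bigr\}_l^m\qquad(m\leq l),
\end{equation}
summed over partitions. By (\ref{eq:excl}), $[F]_{l+1}=\cD[F]_l$ as soon as
$\ell^l\geq\max|z_i-z_1|$. For such $l$, we define \emph{correlation functions}
and \emph{operator products} by
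\begin{equation}\label{eq:corr}
\la F\ra\,\one=\cD^{-l}P_0[F]_l,\qquad
\mu(a,b;z)=\cD^{-l}P\,[a(0)b(z)]_l\in\cO .
\end{equation}
They are covariant under translations and rotations, and conserve parity and
charges. When $K=0$ we recover $\la\ \ra_0$, by (\ref{eq:Z}). For general $K$ we
do not claim that they are symmetric in their arguments.
\end{nolabel}

\begin{lem}\label{lem:ope}
The following hold locally uniformly in the points of $F$.
\begin{enumerate}
\item For $a\in\cO_{\leq\Delta}$, $b\in\cO_{\leq\Delta'}$ and $z\to0$,
\[
\la a(0)b(z)F\ra=\la\mu(a,b;z)(0)\,F\ra+O(|z|^{\Lambda+1/4-\Delta-\Delta'}).
\]
\item For $a\in\cO_\Delta$, $M\to\infty$ and $|w-z_1|\geq\ell^{M-1}$,
\[
\bigl\|[Fa(w)]_M-\la F\ra[\one(z_1)a(w)]_M\bigr\|
\leq C\ell^{-M(\Delta+1-2\delta)}\exp(-c\ell^{-M}|w-z_1|).
\]
Hence $\la Fa(w)\ra=\la F\ra\la\one(z_1)a(w)\ra+O(|w|^{-\Delta-3/4})$ as
$w\to\infty$. If $F$ is odd, then $\la Fa(w)\ra=O(|w|^{-\Delta-5/4})$.
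\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\ell^{m-1}<|z|\leq\ell^m$ and apply (\ref{eq:restart}) to both sides.
Partitions separating $a$ from $b$ contribute nothing. Those joining a point of
$F$ to another point are negligible by (\ref{eq:size}). The difference of the
remaining terms is an insertion of $(1-P)[a(0)b(z)]_m$ at level $m$. This measure
has norm $O(\ell^{-m(\Delta+\Delta'+2\delta)})$. By Lemma \ref{lem:prod}(1) and
(\ref{eq:spec}), its contribution is smaller by a factor
$\ell^{m(\Lambda+1/2-\delta)}$.

(2) Apply (\ref{eq:restart}) at a fixed level $m$ with $\ell^m$ larger than the
diameter of $F$. The term joining $F$ to $a(w)$ is $O(e^{-c|w|})$. What remains
is an insertion of $(1-P_0)[F]_m$ together with $\cD^ma$. Use Lemma
\ref{lem:prod}(1), with level $M$ in the role of level $0$, and (\ref{eq:spec}).
By Example \ref{ex:model}(1), the first insertion contributes
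$\ell^{-M(1-\delta)}$, or $\ell^{-M(3/2-\delta)}$ if it is odd. The second
contributes $\ell^{-M(\Delta-\delta)}$. Passing to correlation functions costs a
further $\ell^{M\delta}$.
\end{proof}

\section{The flow of a modulus}\label{sec:flow}

\begin{nolabel}
Let $\kappa$ depend analytically on a parameter $s$, with $\partial_s\kappa=\phi$
and $\phi\in\cO_2$. For an analytic section $a$ of $\cO_{\leq\Delta}$ put
\begin{equation}\label{eq:Q}
N_ma=\partial_s(\cD^ma)-\int_{|w|>\ell^m}[a(0)\phi(w)]_m\,d^2w,
\qquad Q_ma=\cD^{-m}P_{\leq\Delta}N_ma .
\end{equation}
The integral converges by (\ref{eq:size}), and each $Q_m$ is a connection on
$\cO_{\leq\Delta}$.
\end{nolabel}

\begin{nolabel}\label{no:ode}
Call $\one$, the currents, and the vectors in $\cC^\pm$ \emph{protected}. Our
unknowns are $\kappa$ and, for each protected $e\in\cH_\Delta$, a field in
$\cO_{\leq\Delta}$ with the same spin, parity and charges, linear in $e$. We
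denote this field again by $e$. For a holomorphic current $W$ of weight $h$, and
$b\in\cO_\Delta$ with $\Delta'=h+\Delta-k-1\leq\Lambda$, define
\begin{equation}\label{eq:mode}
W_{(k)}b=\frac{\pm1}{2\pi i}\,P_{\Delta'}\oint_{|z|=1}z^k\mu(b,W;z)\,dz ,
\end{equation}
with the Koszul sign, and similarly for antiholomorphic currents. Here
$P_{\Delta'}=0$ if $\cH_{\Delta'}=0$. Given $g\in\cV_\C$, the right side of
(\ref{eq:g}) now defines an even, neutral, rotation invariant field
$\phi\in\cO_2$. Consider the system
\begin{equation}\label{eq:ode}
\partial_s\kappa=\phi,\qquad Q_0e=0\quad\text{for all protected }e,
\end{equation}
starting at $s=0$ from $\kappa=0$ and the vectors $e\in\cH$. Trivialize
$\cO_\Delta$ by $P_\Delta|_{\cH_\Delta}$. Then (\ref{eq:ode}) is an autonomous
differential equation on a Banach space, whose right side is analytic, and linear
in $g$. For small $g$ it has a unique solution on $|s|<2$, which is an analytic
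function of $sg$. If $g\in\cV$ and $s$ is real, uniqueness shows that $\kappa$ and
$\phi$ are fixed by $\Theta$. Then $\Theta$ induces an involution $\theta$ of
$\cO$, which fixes $\one$.

By Cauchy's estimates, the bounds of Section \ref{sec:fields} hold also for
derivatives and Taylor coefficients in $s$. We may therefore use them when
computing modulo $s^n$.
\end{nolabel}

\begin{lem}\label{lem:action}
Suppose that $\cD\phi=\ell^{-2}\phi$ and $\la\one(0)\phi(w)\ra=0$ modulo $s^n$.
Then, modulo $s^n$, every section $a$ of $\cO_{\leq\Delta}$ satisfies
\begin{equation}\label{eq:Qrec}
Q_m\cD a=\cD Q_{m+1}a,\qquad
Q_{m+1}a-Q_ma=\int_{\ell^m<|w|<\ell^{m+1}}P_{\leq\Delta}\,\mu(a,\phi;w)\,d^2w .
\end{equation}
Moreover, for a product $F$ of sections $a_i$ of $\cO_{\leq\Delta_i}$,
\begin{equation}\label{eq:action}
\partial_s\la F\ra=\lim_{m\to-\infty}\Bigl(\int_{\Omega_m}\la F\phi(w)\ra\,d^2w
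+\la Q_mF\ra\Bigr),
\end{equation}
locally uniformly in the points. Here $\Omega_m=\C\setminus\bigcup B(z_i,\ell^m)$,
and $Q_m$ acts on $F$ by the Leibniz rule.
\end{lem}

\begin{proof}
The first identity follows from (\ref{eq:cov}). The hypothesis says that
$\partial_sK=\int[\phi(w)]_l\,d^2w$ at every level $l$. By Lemma \ref{lem:R},
(\ref{eq:rec}) and (\ref{eq:excl}),
\[
\partial_s(\cD^{m+1}a)=\cD\,\partial_s(\cD^ma)
+\int_{|w|>\ell^m}\bigl([a(0)\phi(w)]_{m+1}-\cD[a(0)\phi(w)]_m\bigr)d^2w,
\]
which gives the second. In particular $Q_m\one=Q_0\one=0$ for all $m$.

In the same way, differentiating (\ref{eq:rec}) adds $\phi(w)$ as a last
insertion. With $k_i=\cD^ma_i$, and $M$ large and fixed,
\[
\partial_s\{k_1\cdots k_j\}^m_M=\sum_i\{k_1\cdots\partial_sk_i\cdots k_j\}^m_M
+\int_{\Omega_m}\{k_1\cdots k_j\,[\phi(w)]_m\}^m_M\,d^2w .
\]
Compare the integrand with the expansion (\ref{eq:restart}) of $[F\phi(w)]_M$. The
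other terms of that expansion are negligible, even after integration, except those
in which $\phi(w)$ is paired with a single $a_i$. These combine with the first sum
to give insertions of $N_ma_i$. Now $\|N_ma_i\|=O(\ell^{-m(\Delta_i+2\delta)})$,
so by Lemma \ref{lem:prod}(1) the part $(1-P_{\leq\Delta_i})N_ma_i$ contributes
$O(\ell^{m/4})$. Hence
\begin{equation}\label{eq:dF}
\partial_s[F]_M=\lim_{m\to-\infty}\Bigl(\int_{\Omega_m}[F\phi(w)]_M\,d^2w+[Q_mF]_M\Bigr).
\end{equation}

Finally let $M\to\infty$. Up to errors $O(\ell^{-M/2})$, we may replace $[F]_M$ on
the left by $\la F\ra\cD^M\one$. By Lemma \ref{lem:ope}(2), we may likewise
replace $F$ by $\la F\ra\one(z_1)$ in the part of the integral with
$|w-z_1|>\ell^M$. After moving this part to the left, the left side is
$(\partial_s\la F\ra)\cD^M\one+\la F\ra N_M\one$. Apply $\cD^{-M}P_0$ and use
$Q_M\one=0$. Since $\la F\phi(w)\ra=O(|w|^{-11/4})$ is integrable at infinity, we
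obtain (\ref{eq:action}).
\end{proof}

\section{Supersymmetry along the flow}\label{sec:susy}

\begin{prop}\label{prop:susy}
The solution of (\ref{eq:ode}) has the following properties.
\begin{enumerate}
\item[(a)] Correlation functions are continuous at distinct points, graded
symmetric, and unchanged by deleting a factor $\one$.
\item[(b)] $\cD e=\ell^{-\Delta}e$ for every protected $e$ of dimension $\Delta$.
\item[(c)] Correlation functions are holomorphic, respectively antiholomorphic, in
the position of a current. The currents have the operator products of the
$N=(4,4)$ algebra with central charge $6$.
\item[(d)] For every $a\in\cO$,
$\operatorname{res}_{z=x}\la T(z)a(x)F\ra=\partial_x\la a(x)F\ra$, and similarly
for $\bar T$.
\end{enumerate}
Moreover $\cD\phi=\ell^{-2}\phi$, and (\ref{eq:mode}) gives the Laurent
coefficients of $W(z)b(0)$ in all correlation functions.
\end{prop}

\begin{proof}
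Everything is analytic in $s$, locally uniformly in the points, and (a)--(d) hold
at $s=0$. We assume that they hold modulo $s^n$. We shall deduce the last sentence
modulo $s^n$, and (a)--(d) modulo $s^{n+1}$. Equalities below are modulo $s^n$.
Note that by iterating (d), correlation functions are smooth.

Two remarks will be used repeatedly. First, $\ell^\Delta\cD$ is now unipotent on
$\cO_\Delta$, so $\cD^j$ acts there as $\ell^{-j\Delta}$ times a polynomial in
$j\in\Z$. Second, finitely many of the functionals $b\mapsto\la b(0)F\ra$ serve as
coordinates on $\cO$, because this is so at $s=0$.

\smallskip
\emph{Step 1: modes.} In the notation of (\ref{eq:mode}), let
$c_j(b)=\frac{\pm1}{2\pi i}\oint_{|z|=\ell^{-j}}z^k\mu(b,W;z)\,dz$. By
(\ref{eq:cov}) and (b),
\begin{equation}\label{eq:cj}
c_j(b)=\ell^{j(h-k-1)}\cD^jc_0(\cD^{-j}b).
\end{equation}
So the component of $c_j(b)$ in $\cO_{\Delta''}$ is $\ell^{j(\Delta'-\Delta'')}$
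times a polynomial in $j$. By (c) and Lemma \ref{lem:ope}(1),
\[
\la c_j(b)(0)F\ra=\operatorname{res}_{z=0}z^k\la W(z)b(0)F\ra
+O(\ell^{j(\Delta'-\Lambda-1/4)})\qquad(j\to\infty).
\]
Thus $c_{j+1}(b)-c_j(b)=O(\ell^{j(\Delta'-\Lambda-1/4)})$. As
$\Delta''\leq\Lambda$, this forces $c_j(b)$ to be constant. It therefore lies in
$\cO_{\Delta'}$, equals $W_{(k)}b$, and represents the residue. By the usual
contour argument, the operators (\ref{eq:mode}) satisfy the $N=(4,4)$ relations
wherever they are defined. By (\ref{eq:cj}) we have
$\cD W_{(k)}=\ell^{k+1-h}W_{(k)}\cD$, and hence $\cD\phi=\ell^{-2}\phi$.

For $b\in\cO_\Delta$ with $\Delta>0$ we have $\la\one\,b\ra=\la b\ra=0$. So Lemma
\ref{lem:action} applies. Also, by Lemma \ref{lem:ope}(2), correlation functions
are $O(|w|^{-\Delta-3/4})$ as the position $w$ of $b$ tends to infinity. For an
odd holomorphic current $G$ the same lemma, together with holomorphy, gives
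\begin{equation}\label{eq:decay}
\la G(z)F\ra=O(z^{-3}).
\end{equation}

\smallskip
\emph{Step 2: the field $\phi$.} Let $\Phi$ be a protected field coming from
$\cC^+$. Modes conserve charges. So by Example \ref{ex:model}(1),(3), $\Phi$ is
killed by all positive modes, by $J_0^+$ and $(J^-_0)^2$, and by $\cG^+_{-1/2}$.
Then $2J^0_0(J^0_0-1)\Phi=(J_0^+)^2(J_0^-)^2\Phi=0$. On the space of such $\Phi$
the operator $J_0^0$ is invertible, being the identity at $s=0$. Hence
$J^0_0\Phi=\Phi$. The same holds for the antiholomorphic copy, and with opposite
charges for $\cC^-$. Lemma \ref{lem:modulus} and (d) now show that for a
holomorphic current $W$, with $\Psi=W_{(1)}\phi$, the function
\begin{equation}\label{eq:total}
H(z,w)=\la W(z)\phi(w)F\ra-\partial_w\frac{\la\Psi(w)F\ra}{z-w}
\end{equation}
is regular at $z=w$. For $W=T$ we have $\Psi=\phi$. We shall also need the
elementary fact that
\begin{equation}\label{eq:circle}
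\lim_{\epsilon\to0}\oint_{|u|=\epsilon}u^{j}f(u)\,d\bar u=0
\qquad\text{for $f$ smooth and $j\in\Z$}.
\end{equation}
Indeed, for $q\geq0$ the form $u^p\bar u^q\,d\bar u$ integrates to zero unless
$p=q+1$, and then to $O(\epsilon^2)$.

\smallskip
\emph{Step 3: proof of (b) and (a).} For a protected $e$ of dimension $\Delta$,
put
\[
b_m=\int_{\ell^m<|w|<\ell^{m+1}}\mu(e,\phi;w)\,d^2w=(\ell^\Delta\cD)^{-m}b_0 .
\]
We claim that $P_{\leq\Delta}b_m=0$. By the first remark, it suffices to show that
$P_{\leq\Delta}b_m\to0$ as $m\to-\infty$. By Lemma \ref{lem:ope}(1),
$\la b_m(0)F\ra$ differs by $o(1)$ from the integral of $\la e(0)\phi(w)F\ra$ over
the annulus. If $e=\one$, this integral tends to zero. If $e$ is a current, it
tends to zero by (\ref{eq:total}), Stokes' theorem and (\ref{eq:circle}).

Now let $e=\Phi$ come from $\cC^+$ (the case of $\cC^-$ is symmetric). The
components of $b_m$ in $\cO_{\Delta''}$ with $\Delta''>1$ tend to zero. The
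remaining component has charges $(1,1)$, and is detected by $F=\Phi'(1)$ with
$\Phi'$ from $\cC^-$. So it is enough to show that
$\la\Phi(0)\phi(w)\Phi'(1)\ra=0$. The field $\phi$ is a sum of terms
$G_{-1/2}\psi$, with $G\in\cG^\pm$ and $\psi$ killed by positive holomorphic
modes. The function $f(z)=\la G(z)\psi(w)\Phi(0)\Phi'(1)\ra$ has at most simple
poles at $w$, $0$ and $1$. It is regular at $1$ if $G\in\cG^-$, and at $0$ if
$G\in\cG^+$. By (\ref{eq:decay}) and the residue theorem for $zf$, respectively
$(z-1)f$, its residue at $w$ vanishes. This proves the claim.

By (\ref{eq:Qrec}) and (\ref{eq:ode}), $Q_me=0$ for all $m$, and so
$Q_0(\cD e-\ell^{-\Delta}e)=0$. A section which vanishes modulo $s^n$, together
with its covariant derivative, vanishes modulo $s^{n+1}$. This proves (b). The
right side of (\ref{eq:action}) is continuous and graded symmetric. Since
$Q_m\one=0$, it is unchanged by deleting $\one$. This proves (a).

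\smallskip
\emph{Step 4: proof of (c) and (d).} Apply (\ref{eq:action}) to $W(z)F$, where $W$
is a holomorphic current, and integrate the second term of (\ref{eq:total}) by
Stokes' theorem. We have $Q_mW=0$. The circle about $z$ contributes nothing in the
limit by (\ref{eq:circle}), and infinity contributes nothing by Step 1. With
$\Omega_m$ referring to the points of $F$ only, we get
\begin{multline}\label{eq:dW}
\partial_s\la W(z)F\ra=\lim_{m\to-\infty}\Bigl(\int_{\Omega_m}H(z,w)\,d^2w\\
+\frac i2\int_{\partial\Omega_m}\frac{\la\Psi(w)F\ra}{z-w}\,d\bar w
+\la W(z)Q_mF\ra\Bigr).
\end{multline}
Each term is holomorphic in $z$, and so the limit is too. Differentiating in $z$
and using (\ref{eq:circle}) again, we see that (\ref{eq:action}) also holds for
products containing a derivative of a current, if $Q_m$ is taken to kill it.

Write $F=a(x)F'$. Multiply (\ref{eq:dW}) by $(z-x)^k$ with $k\geq0$, and integrate
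over a small fixed circle about $x$. Since $H$ is regular at $z=w$, the contour in
the first term can be shrunk to $x$. Let $\gamma_m$ be the component of
$\partial\Omega_m$ about $x$, and let $W_{(k)}a$ stand for the residue, whatever
its dimension. Then
\begin{multline}\label{eq:dmode}
\partial_s\la(W_{(k)}a)(x)F'\ra=\lim_{m\to-\infty}\Bigl(
\int_{\Omega_m}\la(W_{(k)}a)(x)F'\phi(w)\ra\,d^2w\\
+\frac i2\int_{\gamma_m}(w-x)^k\la\Psi(w)F\ra\,d\bar w
+\operatorname{res}_{z=x}(z-x)^k\la W(z)Q_mF\ra\Bigr).
\end{multline}

Suppose that $a$ is a holomorphic current. Then $\la\Psi(w)F\ra$ is a smooth
function divided by a power of $w-x$, so the middle term tends to zero by
(\ref{eq:circle}). Let $A$ be the value of $W_{(k)}a$ prescribed by the $N=4$
algebra, a combination with constant coefficients of $\one$, currents and their
derivatives. By induction the other two terms tend to $\partial_s\la A(x)F'\ra$.
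So $W_{(k)}a=A$ modulo $s^{n+1}$. Antiholomorphic currents are treated in the same
way. A correlation function containing $W(z)\bar W(x)$ is holomorphic in
$(z,\bar x)$ off a totally real plane, hence regular across it. This proves (c).

Finally take $W=T$, $k=0$, and any section $a$ of $\cO$. Then $\Psi=\phi$, and the
middle term of (\ref{eq:dmode}) is exactly the contribution of the moving boundary
to $\partial_x\int_{\Omega_m}\la F\phi(w)\ra\,d^2w$. By induction, the bracket in
(\ref{eq:dmode}) is $\partial_x$ of the bracket in (\ref{eq:action}). The same
holds for $\bar T$ and $\partial_{\bar x}$. All the limits are locally uniform,
and (d) follows.
\end{proof}

\section{Superconformal field theories from moduli}\label{sec:main}

\begin{nolabel}
For small $g\in\cV$, let $\cO_g$ and $\la\ \ra_g$ be the fields and correlation
functions given by (\ref{eq:ode}) at $s=1$. We identify $\cO_g$ with
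$\cH_{\leq\Lambda}$ through the projections $P_\Delta$.

To prove positivity we use the Lyapunov--Perron method in the following form. Let
$A$ be a bounded operator on a Banach space $B_u\oplus B_s$, preserving the
summands, with spectrum outside the circle of radius $\lambda$ on $B_u$ and inside
it on $B_s$. Consider
\begin{equation}\label{eq:LP}
u_{m+1}=Au_m+f_m(u_m),\qquad m_0\leq m<M .
\end{equation}
Require the $B_u$--component of $u_M$ to vanish. If $m_0>-\infty$, prescribe the
$B_s$--component of $u_{m_0}$ as a bounded affine function of its
$B_u$--component. When the $f_m$ are constant, we solve for the $B_u$--component
backwards and then for the $B_s$--component forwards. This solution operator is
bounded for the norm $\sup\lambda^{-m}\|u_m\|$, uniformly in $m_0$ and $M$. So
when the $f_m$ have small Lipschitz constants, the contraction principle gives a
unique solution, bounded in terms of the $f_m(0)$ and the boundary data.
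\end{nolabel}

\begin{thm}\label{thm:main}
For every integer $\Lambda\geq3$ there is a neighborhood $U$ of $0$ in
$\cV\cong\R^{80}$ such that the functions
$\la a_1(z_1)\cdots a_n(z_n)\ra_g$, for $g\in U$, $a_i\in\cO_g$ and distinct
$z_i\in\C$, have the following properties.
\begin{enumerate}
\item \emph{(Convergence.)} They are given by power series in $g$, which converge
on a complex neighborhood of $U$ independent of $n$, the $a_i$ and the $z_i$. At
$g=0$ they are those of the K3 model of Example \ref{ex:model}. Along each ray
$sg$ they satisfy the equation (\ref{eq:action}) of conformal perturbation theory,
with a primary field $\phi$ of weight $(1,1)$ that equals $g$ at $s=0$.
\item \emph{(Locality.)} They are smooth, graded symmetric and Euclidean
covariant, and have the operator product expansion of Lemma \ref{lem:ope}(1). If
$F'$ is translated to infinity, then $\la FF'\ra_g\to\la F\ra_g\la F'\ra_g$.
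\item \emph{(Supersymmetry.)} $\cO_g$ contains an identity field, and holomorphic
and antiholomorphic currents which generate the $N=(4,4)$ algebra of central
charge $6$, with $L_{-1}=\partial$ and $\bar L_{-1}=\bar\partial$. A current of
weight $h$ has poles of finite order and is $O(|z|^{-2h})$ at infinity. In
particular the Ward identities for M\"obius transformations hold.
\item \emph{(Unitarity.)} If $F$ is a linear combination of products of fields in
the upper half plane, then $\la\Theta F\cdot F\ra_g\geq0$.
\item \emph{(Nontriviality.)} For $g$ outside a proper analytic subset, the only
holomorphic fields in the $18$--dimensional space of fields of spin one in
$\cO_1$ are the linear combinations of $J^0,J^\pm$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) This follows from \ref{no:ode}, Lemma \ref{lem:action} and Proposition
\ref{prop:susy}. The smallness required of $K$ in Section \ref{sec:fields} does
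not depend on the number of insertions.

\smallskip
(2) Only the last claim is new. Argue as in Lemma \ref{lem:ope}(2), with both $F$
and $F'$ replaced by single insertions at a fixed level. Their components outside
$\cO_0$ contribute $o(1)$, while $\cD\one=\one$ and $\la\one\,\one\ra_g=1$.

\smallskip
(3) By Proposition \ref{prop:susy} and Lemma \ref{lem:ope}(1), it remains to check
the decay. Lemma \ref{lem:ope}(2) and holomorphy give $O(z^{-2})$ for the $J$'s,
and $O(z^{-3})$ for the $G$'s and $T$. So a mode $G_{1/2}$, taken on a contour
around all insertions, gives zero. By (\ref{eq:GG}) the same holds for $L_1$,
which means that $T$ is $O(z^{-4})$.

\smallskip
(4) We approximate $\la\ \ra_g$ by finite gases in which no polymer meets the real
axis. Let $\epsilon=\|g\|$, write $K(s)$ and $\phi_s$ for the solution of
(\ref{eq:ode}), and let $\cD$ refer to $s=1$.

\emph{A fixed point.} Let $\mathbf K=\int_0^1ds\int_\C\tau_x\phi_s\,d^2x$, where
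the polymers of $\phi_s$ are given the label $s$. Without labels this is $K(1)$.
In a cluster whose leader has label $s$, the other members are distributed by
$K(s)$. Since $\cR_{K(s)}(\phi_s)=\ell^{-2}\phi_s$, we get
$\cR(\mathbf K)=\mathbf K$.

\emph{Finite volume.} Fix a radial Lipschitz function $t:\C\to[0,1]$, supported in
the unit disc and equal to $1$ near $0$, and a large level $M$. For $m\leq M$ let
$\hat K_m$ be the restriction of $\mathbf K$ to polymers whose label $s$ and
anchor $x$ satisfy $s<t(\ell^{m-M}x)$. For a leader in $\hat K_m$ anchored at $x$,
the missing polymers of smaller label anchored at $x'$ have density of norm
$O(\epsilon\ell^{m-M}|x-x'|)$. By the derivative formula and the exponential decay
in Lemma \ref{lem:R},
\[
\|\cR(\hat K_m)-\hat K_{m+1}\|\leq C\epsilon\,\ell^{m-M}.
\]
The equation $K_{m+1}=\cR(K_m)$ for $K_m=\hat K_m+u_m$ has the form (\ref{eq:LP}),
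with $(Ak)_x=\ell^2\cD_0k_{\ell x}$ and Lipschitz constants $O(\epsilon)$. Take
$m_0=-\infty$ and $\lambda=\ell^{1/4}$, with $B_u$ the part of dimension at most
$3/2$. We obtain activities $K_m$, $m\leq M$, with
\begin{equation}\label{eq:Km}
K_{m+1}=\cR(K_m),\qquad\|K_m-\hat K_m\|\leq C\epsilon\,\ell^{(m-M)/4}.
\end{equation}
They are $\Theta$--invariant and anchored in $|x|\leq\ell^{M-m}$, since the
iteration preserves these properties.

\emph{Opening the mirror.} Now fix a level $m_0\ll0$. Let $d$ be minus the
restriction of $K_{m_0}$ to polymers whose zone meets $\R$. Give these polymers the
label $2$, and a new anchor distributed uniformly over the points of $\R$ within
distance $2$ of the skeleton. Since $K_{m_0}$ is a value of $\cR$, it has the
spare weight $e^{|p|}$ of Lemma \ref{lem:R}. Hence $d$ is an activity anchored on
$\R$, of norm $O(\epsilon)$.

For activities $d_m$ anchored on $\R$ with label $2$, the equation
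\[
K_{m+1}+d_{m+1}=\cR(K_m+d_m)
\]
has the form (\ref{eq:LP}), with $(Ak)_x=\ell\cD_0k_{\ell x}$, $f_m(0)=0$ and
Lipschitz constants $O(\epsilon)$. Take $\lambda=\ell^{-1/4}$, with $B_u$ the part
of dimension at most $1$. For $v\in B_u$, define $\iota v$ by moving skeletons and
packings by $2i$ and by $-2i$ and averaging, without moving anchors. This changes
a field of dimension at most $1$ only by derivatives, which have dimension at
least $2$. So the $B_u$--component of $\iota v$ is $v$, and
$d_{m_0}\in d+\iota B_u$ is an admissible boundary condition. We obtain a
$\Theta$--invariant solution, anchored in $|x|\leq\ell^{M-m}$ apart from the
effect of moving the anchors of $d$, with
\begin{equation}\label{eq:dm}
\|d_m\|\leq C\epsilon\,\ell^{(m_0-m)/4}.
\end{equation}
To control that effect, note that the density of $d$ decays exponentially outside
$|x|\leq\ell^{M-m_0}$. A merger is anchored at its leader, so we may include the
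weight $1+|\ell^{m-M}x|^2$ in the norm of the density of $d_m$ without changing
the argument. Thus each $d_m$ has finite mass, and $K_M+d_M$ has mass
$O(\epsilon)$.

\emph{Positivity.} We may assume that all terms of $F$ contain a factor $\one$ at
one fixed point, and we let this factor be the first in (\ref{eq:rec}). Replace
each field $a$ of $F$ by $\cD^{m_0}a$, and discard the polymers which meet $\R$.
The discarded part is negligible as $m_0\to-\infty$. Let $\mathcal Z$ be the value
of $Z(K_{m_0}+d_{m_0};\,\cdot\,)$ on these insertions and their reflections, with
the coefficients of $\Theta F\cdot F$. Once labels and anchors are forgotten,
$K_{m_0}+d_{m_0}$ is $\Theta$--invariant and carried by polymers disjoint from
$\R$. Polymers on opposite sides of $\R$ are always compatible. Therefore
\[
\mathcal Z=\la\Theta\mathcal F\cdot\mathcal F\ra_0\geq0,
\]
where $\mathcal F$ is a finite measure on packings in the upper half plane. The
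inequality passes from finite sums to finite measures because the kernel is
continuous, and bounded by Lemma \ref{lem:bound}.

\emph{The limit.} By (\ref{eq:Z}), we can compute $\mathcal Z$ by running
(\ref{eq:rec}) from level $m_0$ to level $M$, with $K_m+d_m$ in place of $K(1)$,
and then applying $Z(K_M+d_M;\,\cdot\,)$. Let first $M\to\infty$ and then
$m_0\to-\infty$. Fix a level $m_1$ such that $\ell^{m_1}$ exceeds the diameter of
$\Theta F\cdot F$.

At the levels $m\leq m_1$, the effect of $K_m-K(1)$ tends to zero with $M$, by
(\ref{eq:Km}) and Lemma \ref{lem:R}. A cluster containing an insertion and a
polymer of $d_m$ has diameter at least $c\ell^{-m}$. So by (\ref{eq:dm}) the
effect of the $d_m$ is at most
\[
\sum_{m\leq m_1}C^{|m|+1}\exp(-c\ell^{-m})\,\ell^{(m_0-m)/4}=O(\ell^{m_0/4}).
\]
Above $m_1$ there is a single insertion, evolving by operators which differ from
$\cD$ by $O(\epsilon\ell^{(m-M)/4}+\epsilon\ell^{(m_0-m)/4})$. These errors are
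summable, and $\cD^j\to P_0$ since $\cD\one=\one$. So at level $\lfloor M/2\rfloor$
the insertion is $\la\Theta F\cdot F\ra_g\one+o(1)$. The remaining steps, followed
by $Z$, form a uniformly bounded linear functional, whose value $\zeta$ on $\one$
is $1+O(\epsilon)$. Hence
\[
0\leq\mathcal Z=\zeta\,\la\Theta F\cdot F\ra_g+o(1).
\]
The number $\la\Theta F\cdot F\ra_g$ is real, by $\Theta$--invariance and graded
symmetry, and $\operatorname{Re}\zeta\geq1/2$. This proves (4).

\smallskip
(5) The momenta of a modulus $g$ have four odd entries $a_i$. So $j_1g=0$ for
every $j\in\mathfrak{sl}_2^{\oplus6}$, and $j(z)g(w)\sim(j_0g)(w)/(z-w)$. Apply
$\partial_{\bar z}$ to (\ref{eq:action}) at $s=0$, for a product containing
$j(z)$. The field $Q_mj$ has spin one and dimension one, so it is holomorphic at
$s=0$. We find
\[
\bar L_{-1}j=\pi\,j_0g+O(\|g\|^2).
\]
By analyticity, it suffices to find $g\in\cV$ which is killed by no nonzero
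$j=\sum_{l=2}^6j^{l}$, where $j^l$ lies in the $l$-th copy. As $g$ is real, we
need only consider $j$ in the compact form.

Let $E_l$ be the doublet of the $l$-th copy. The fields of weight $(\frac32,0)$
form $E_1\otimes\dots\otimes E_6$, and the odd currents form a subspace
$E_1\otimes V$ with $V\neq0$. The holomorphic factor of a vector of $\cC^+$ lies
in some $E_1\otimes E_k$ with $k\geq2$, and $G_{-1/2}$ acts on it by contraction
with $G$. Thus $\cV_\C=\bigoplus_{k\geq2}U_k\otimes\bar U_k$, where
$U_k\subset\bigotimes_{l\neq1,k}E_l$ is spanned by the contractions of $V$ with
$E_k$. All $U_k$ and $\bar U_k$ have rank $4$, since $\cV_\C$ has rank $80$. Choose
$g\in\cV$ whose five components are nondegenerate tensors. If $j_0g=0$, then for
each $k$ the operator $\sum_{l\neq1,k}j^l$ kills $U_k$, and so it kills $V$. These
five relations imply that each $j^l$ kills $V$. A nonzero element of
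$\mathfrak{su}_2$ is invertible on the doublet, so $j=0$.
\end{proof}

\begin{rem}\hfill
\begin{enumerate}
\item The $\Z_2$--orbifold of a torus model has at least six holomorphic fields of
weight one, the bilinears in its four fermions. Part (5) says that generically
only three survive, so the family leaves the orbifold locus.
\item Sections \ref{sec:polymers} and \ref{sec:fields} use little about the
starting point beyond Lemma \ref{lem:bound} and a gap in the spectrum.
Supersymmetry enters only in Section \ref{sec:susy}. There the
$\mathfrak{sl}_2$ in the $N=4$ algebra is essential to Step 2, and we make no
claim about Calabi--Yau models with only $N=2$ supersymmetry.
\item The neighborhood $U$ depends on $\Lambda$. We have not treated surfaces of
higher genus, and in particular have not proved modular invariance. Nor have we
continued the family to large volume, where its half-twist is expected to approach
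the cohomology of the chiral de Rham complex \cite{Kap}.
\end{enumerate}
\end{rem}

\end{document}
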